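\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Gleason parts and hyperbolic geometry]{Gleason parts and hyperbolic geometry for multipliers of the Drury--Arveson space and of the full Fock space}
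\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the Gleason parts of the maximal ideal space of $\cM_n$, the multiplier algebra of the Drury--Arveson space on the unit ball $\BB_n\subset\CC^n$. It is proved that every part is either a single point or an analytic copy of $\BB_n$, and that the second case occurs precisely at the points which lie in the closure of an interpolating sequence. On each nontrivial part, the hyperbolic metric $\delta$ defined by Harnack inequalities is the Poincar\'e--Bergman distance. This extends Hoffman's theorem on $H^\infty(\DD)$ to every finite dimension.

We also obtain an embedding theorem of Wermer type for the noncommutative analytic Toeplitz algebra $F_n^\infty$. For every character $\varphi$ there is a set $J$ such that, for each Hilbert space $\cH$, the Harnack part of the representation $\varphi I_\cH$ is isometric to the noncommutative ball
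$$
[B(\cH)^J]_1:=\Big\{(X_j)_{j\in J}:\ \Big\|\sum_{j\in J}X_jX_j^*\Big\|<1\Big\}
$$
with Popescu's hyperbolic metric, and the elements of $F_n^\infty$ are free holomorphic functions on it.
\end{abstract}

\maketitle

\section*{Introduction}

Gleason \cite{G} divided the maximal ideal space of a function algebra into parts, by means of the relation $\|\varphi-\chi\|<2$, in order to find analytic structure in it. In general there is none to be found \cite{Ga}. For Dirichlet algebras (Wermer \cite{W}) and logmodular algebras (Hoffman \cite{H1}), however, every part is a point or an analytic disc. For $H^\infty(\DD)$, Hoffman \cite{H2} obtained the following complete description.
\begin{enumerate}
\item A character has a nontrivial part if and only if it lies in the closure of an interpolating sequence.
\item Each nontrivial part is the image of $\DD$ under a limit of conformal automorphisms.
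\item This parametrization is one-to-one and preserves the Poincar\'e distance $\delta_P(z,w):=\tanh^{-1}\left|\frac{z-w}{1-\bar zw}\right|$.
\end{enumerate}
His proof depends on a factorization theorem for Blaschke products. See \cite{Ta} for a recent alternative approach in the disc.

In multivariable operator theory, $H^\infty(\DD)$ has two counterparts. One is the noncommutative analytic Toeplitz algebra $F_n^\infty$, the weakly closed unital algebra generated by the left creation operators on the full Fock space with $n$ generators. The other is its commutative quotient $\cM_n$, the multiplier algebra of the Drury--Arveson space $H_n^2$. The latter is the Hilbert space of functions on $\BB_n$ with reproducing kernel
$$
k_w(z):=\frac1{1-\langle z,w\rangle},\qquad z,w\in\BB_n.
$$

Several aspects of these algebras are well understood. Davidson and Pitts \cite{DP1} studied the fibration of the character space of $F_n^\infty$ over the closed ball. Costea, Sawyer, and Wick \cite{CSW} proved the corona theorem for $\cM_n$, and Aleman, Hartz, McCarthy, and Richter \cite{AHMR} characterized its interpolating sequences. We refer to \cite{Ha} for a survey. Extending work of Suciu \cite{Su}, Popescu \cite{Po-hyp} introduced Harnack parts of row contractions as a noncommutative version of Gleason parts, together with a hyperbolic metric $\delta$ on each of them. He showed that the part of $0$ is the open ball $[B(\cH)^n]_1$, and that $\delta$ restricts on $\BB_n$ to the Poincar\'e--Bergman distance $\beta$. Blecher and Labuschagne \cite{BL2} developed Gleason parts for vector-valued characters and gave sufficient conditions for the existence of a Wermer embedding function in that setting. To our knowledge, the parts of $\cM_n$ and of $F_n^\infty$ which lie over the unit sphere have not been described for any $n\ge2$.

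The main goal of this paper is to prove (1)--(3) for $\cM_n$. The second goal is to prove Wermer's theorem for $F_n^\infty$, with Popescu's noncommutative ball in the role of the disc.

We need some notation. Let $\cA$ be a unital norm closed operator algebra. By a {\it representation} we mean a unital completely contractive homomorphism $\pi:\cA\to B(\cH)$. Following \cite{Po-hyp}, we write $\pi\prec_c\rho$ if
$$
\re\pi(a)\le c^2\re\rho(a)\quad\text{for all } m\ge1 \text{ and } a\in M_m(\cA)\text{ with }\re a\ge0,
$$
and we set
$$
\delta(\pi,\rho):=\ln\inf\{c\ge1:\ \pi\prec_c\rho\text{ and }\rho\prec_c\pi\}.
$$
The {\it Harnack part} of $\pi$ consists of the representations on $\cH$ at finite distance from $\pi$. For characters it is enough to take $m=1$. The Cayley transform, together with the invariance of the open unit ball of $\cA$ under $Aut(\DD)$, then gives
$$
\delta(\varphi,\chi)=\sup\{\delta_P(\varphi(a),\chi(a)):\ a\in\cA,\ \|a\|<1\}.
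$$
Hence $\delta(\varphi,\chi)<\infty$ if and only if $\|\varphi-\chi\|<2$, so that Harnack parts and Gleason parts of characters are the same.

In Section 1, we attach to each character $\varphi$ of $F_n^\infty$ a set $J$ and a completely contractive homomorphism $\Gamma:F_n^\infty\to F_J^\infty$. We prove that the representations
$$
\pi_X(a):=\Gamma(a)(X),\qquad X\in[B(\cH)^J]_1,
$$
make up the Harnack part of $\varphi I_\cH$, and that $\delta(\pi_X,\pi_Y)=\delta(X,Y)$ (Theorem \ref{wermer}). In particular, every Gleason part of $F_n^\infty$ is the ball of a Hilbert space with its Poincar\'e--Bergman distance.

The remaining sections concern $\cM_n$, $n<\infty$, and do not depend on Section 1. We identify the points of $\BB_n$ with their evaluation functionals, and we denote by $\psi_w$ the involutive automorphism of $\BB_n$ with $\psi_w(0)=w$. An ultrafilter $\cU$ on $\BB_n$ converges to a character $\varphi$ and defines a {\it Hoffman map at $\varphi$} by
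$$
L_\cU(z)(F):=\lim_{w\to\cU}F(\psi_w(z)),\qquad z\in\BB_n,\ F\in\cM_n.
$$
Our main result (Theorem \ref{hoffman}) is the following alternative.

{\it If $\varphi$ lies in the closure of an interpolating sequence, then every Hoffman map at $\varphi$ is an isometry of $(\BB_n,\beta)$ onto the Gleason part of $\varphi$. Otherwise, the Gleason part of $\varphi$ is $\{\varphi\}$.}

The first assertion is proved in Section 2. As in \cite{AHMR}, the paving theorem of Marcus, Spielman, and Srivastava \cite{MSS} provides nearly orthonormal families of kernels.

The second assertion is the harder one, since there are no Blaschke products to factor. We work instead with positive combinations of kernel functions. In Section 3, we show that differences of kernels which are far apart are almost orthogonal. In Section 4, a stopping time argument and a second use of paving show that two distinct characters with constant Hoffman maps are limits of sets whose kernels generate almost orthogonal cones. In Section 5, an alternating sequence of obstacle problems turns this orthogonality into contractive multipliers which place the two characters arbitrarily far apart. For $n=1$, this gives a proof of Hoffman's theorem which makes no use of zeros of functions.

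Two questions are left open. We do not compute the cardinality of $J$ for a general character of $F_n^\infty$, and we do not know whether a one-point part of $\cM_n$ is always a one-point part of $F_n^\infty$.

\section{Harnack parts of the characters of $F_n^\infty$}

In this section we construct a Fock space inside the Hardy space of a character, and we use it to parametrize the Harnack part. Here $1\le n\le\infty$.

Let $J$ be any set. The full Fock space over $\ell^2(J)$ has an orthonormal basis $\{e_\alpha\}$ indexed by the words in $J$. The algebra $F_J^\infty$ is the commutant of the right creation operators $R_je_\alpha:=e_{\alpha j}$. For $X\in[B(\cH)^J]_1$ put $\|X\|:=\|\sum X_jX_j^*\|^{1/2}$, and for a vector $x$ in the Fock space put $x(X):=\sum_\alpha\langle x,e_\alpha\rangle X_\alpha$. Summing by degrees, we get
\begin{equation}\label{eval}
\|x(X)\|\le(1-\|X\|^2)^{-1/2}\|x\|.
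\end{equation}
The map $f\mapsto f(X):=(fe_\emptyset)(X)$ is a representation of $F_J^\infty$. It is given by the Poisson transform of \cite{Po-poisson}, whose construction applies to any index set.

As in \cite{Po-hyp}, $X\prec_cY$ means that $\re p(X)\le c^2\re p(Y)$ for all matrix-valued noncommutative polynomials $p$ with $\re p\ge0$ on the Fock space, and $\delta(X,Y)$ is defined accordingly. By \cite[Theorem 1.4]{Po-hyp}, applied to finite subfamilies, $\delta(X,0)\le\tanh^{-1}\|X\|$.

The following property, which comes from \cite{Po-analytic}, is the only fact about $F_n^\infty$ that we use.

\begin{lemma}\label{fact}
Let $\cA=F_n^\infty$. If $a\in M_{k,m}(\cA)$ and $\epsilon>0$, then $a^*a+\epsilon I=b^*b$ for some $b$ which is invertible in $M_m(\cA)$.
\end{lemma}
\begin{proof}
The column formed by $a$ and $\sqrt\epsilon I$ is a multi-analytic operator. Let $b$ be the outer factor in its inner-outer factorization \cite{Po-analytic}. Then $b$ has dense range and $b^*b=a^*a+\epsilon I$, so $b$ has a bounded inverse, which is multi-analytic. The constant term of $b$ is therefore invertible, and the final coefficient space of $b$ can be identified with $\CC^m$.
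\end{proof}

For the rest of this section, $\cA$ is any unital operator algebra with the property in Lemma \ref{fact}, $\varphi$ is a character of $\cA$, and $\cI:=\ker\varphi$. The next argument is the usual one for logmodular algebras (see \cite{H1}, \cite{BL1}).

\begin{lemma}\label{unique}
Any two states $\Phi_1,\Phi_2$ of $C^*(\cA)$ which extend $\varphi$ agree on all the products $b^*a$, where $a,b\in\cA$.
\end{lemma}
\begin{proof}
Let $T=a^*a$ and $t>0$, and write $I+tT=b^*b$ with $b$ invertible in $\cA$. By the Schwarz inequality,
$$
\Phi_1(I+tT)\,\Phi_2\big((I+tT)^{-1}\big)\ge|\varphi(b)|^2\,|\varphi(b^{-1})|^2=1.
$$
Differentiating at $t=0$, we get $\Phi_1(T)\ge\Phi_2(T)$. Symmetry and polarization complete the proof.
\end{proof}

Fix a state $\Phi$ extending $\varphi$, and let $C^*(\cA)$ act on its GNS space, with cyclic vector $\Omega$. Using brackets for closed linear spans, we set
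$$
H=H_0:=[\cA\Omega],\qquad H_{k+1}:=[\cI H_k],\qquad \cE:=H_1\ominus H_2.
$$
The spaces $H_k$ are invariant under $\cA$, and $H_1=[\cI\Omega]=H\ominus\CC\Omega$. Let $\{e_j\}_{j\in J}$ be an orthonormal basis of $\cE$. The set $J$ may be empty.

\begin{proposition}\label{wold}
The formula $Z_j(a\Omega):=ae_j$ defines isometries from $H$ into $H_1$, which have orthogonal ranges and commute with $\cA$. The vectors
$$
e_\emptyset:=\Omega,\qquad e_{j_1\cdots j_k}:=Z_{j_k}\cdots Z_{j_1}\Omega
$$
form an orthonormal basis of $\cF:=H\ominus\bigcap_kH_k$.
\end{proposition}
\begin{proof}
Let $P$ be the projection onto $H_1$. If $e\in\cE$, then $Pa^*e=\overline{\varphi(a)}e$ for $a\in\cA$. Hence each unit vector of $\cE$ defines a state extending $\varphi$. Lemma \ref{unique} and polarization give
$$
\langle ae,be'\rangle=\langle a\Omega,b\Omega\rangle\langle e,e'\rangle,\qquad a,b\in\cA,\ e,e'\in\cE,
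$$
which proves the first assertion.

We claim that $N:=H_1\ominus\bigoplus_jZ_jH$ is invariant under $\cA$. Let $T=a^*a$ and $I+tT=b^*b$ as before. Then
$$
P(I+tT)b^{-1}e_j=Pb^*e_j=\overline{\varphi(b)}e_j,
$$
so that $(I+tPT|_{H_1})^{-1}e_j\in Z_jH$ for all $t>0$. Differentiating at $t=0$, we obtain $PTe_j\in Z_jH$. By polarization, $Pa_1^*a_2e_j\in Z_jH$ for all $a_1,a_2\in\cA$. Thus $\langle a_1x,a_2e_j\rangle=0$ for $x\in N$, and the claim follows.

A vector of $N$ which is orthogonal to $\cI N$ is orthogonal to $\cI H_1$, so it belongs to $\cE\cap N=\{0\}$. Therefore $[\cI N]=N$, and
$$
H_{k+1}=N\oplus\bigoplus_jZ_jH_k,\qquad k\ge0.
$$
By induction, $\{e_\alpha\}_{|\alpha|<k}$ is an orthonormal basis of $H\ominus H_k$.
\end{proof}

We identify $\cF$ with the Fock space over $\ell^2(J)$. It reduces each $Z_j$, and $Z_j|_\cF=R_j$. Since $H\ominus\cF$ is invariant under $\cA$, the compression
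$$
\Gamma(a):=P_\cF\,a|_\cF
$$
is a unital completely contractive homomorphism from $\cA$ into $F_J^\infty$, and $\Gamma(a)e_\emptyset=P_\cF a\Omega$. The coordinate functions can be lifted approximately, with no increase in norm.

\begin{lemma}\label{lift}
Given distinct $j_1,\ldots,j_m\in J$ and $\epsilon>0$, there is a row contraction $\theta=(\theta_1,\ldots,\theta_m)$ with entries in $\cI$ such that $\|\theta_i\Omega-e_{j_i}\|<\epsilon$ for all $i$.
\end{lemma}
\begin{proof}
Let $\eta>0$, and choose a row $a=(a_1,\ldots,a_m)$ over $\cI$ with $\|a_i\Omega-e_{j_i}\|<\eta$. Write $a^*a+\eta I=b^*b$ as in Lemma \ref{fact}. Then $u:=ab^{-1}$ is a row contraction over $\cI$, and
$$
\|\varphi(b)\|^2\le\|\Phi(b^*b)\|=1+O(\eta).
$$
Set $\theta:=u\varphi(b)/\max\{1,\|\varphi(b)\|\}$. The entries of $a-u\varphi(b)=u(b-\varphi(b))$ send $\Omega$ into $H_2$, which is orthogonal to $\cE$. Hence $\langle\theta_i\Omega,e_{j_i}\rangle=1+O(\eta)$. Since $\|\theta_i\Omega\|\le1$, the result follows when $\eta$ is small.
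\end{proof}

We can now prove the embedding theorem.

\begin{theorem}\label{wermer}
Let $\varphi$ be a character of $F_n^\infty$, or of any unital operator algebra with the property in Lemma \ref{fact}, and let $\cH$ be a Hilbert space. Set $\pi_X(a):=\Gamma(a)(X)$. Then $X\mapsto\pi_X$ is a bijection from $[B(\cH)^J]_1$ onto the Harnack part of $\pi_0=\varphi I_\cH$, and
$$
\delta(\pi_X,\pi_Y)=\delta(X,Y),\qquad X,Y\in[B(\cH)^J]_1.
$$
\end{theorem}
\begin{proof}
Assume that $X\prec_cY$, and let $a\in M_m(\cA)$ satisfy $\re a\ge0$. Compress $\Gamma(a)$ to the Fock space of a finite subset of $J$, and take Fej\'er means. This produces polynomials with nonnegative real part whose coefficients approximate those of $\Gamma(a)$ in $\ell^2$. By \eqref{eval}, we deduce that $\pi_X\prec_c\pi_Y$.

Conversely, assume that $\pi_X\prec_c\pi_Y$, and let $p$ be a matrix-valued polynomial with $\re p\ge0$. Choose $\theta$ as in Lemma \ref{lift} for the variables of $p$. Since $\theta$ is a row contraction, $\re p(\theta)\ge0$ by \cite{Po-poisson}. Hence $\re p(\pi_X(\theta))\le c^2\re p(\pi_Y(\theta))$. According to \eqref{eval}, $\pi_X(\theta_i)\to X_{j_i}$ and $\pi_Y(\theta_i)\to Y_{j_i}$ as $\epsilon\to0$. Thus $X\prec_cY$, and we see also that $\pi_X$ determines $X$. The map is therefore an isometry into the Harnack part of $\varphi I_\cH$.

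It remains to prove surjectivity. Let $\pi\prec_c\varphi I_\cH$ and $\varphi I_\cH\prec_c\pi$, and let $\tilde\pi$ be a completely positive extension of $\pi$ to $C^*(\cA)$. For a unit vector $\xi$, the functional $c^2\varphi-\langle\pi(\cdot)\xi,\xi\rangle$ has nonnegative real part whenever $\re a\ge0$, so it extends to a positive functional $\omega$ on $C^*(\cA)$. The state $c^{-2}(\omega+\langle\tilde\pi(\cdot)\xi,\xi\rangle)$ extends $\varphi$, and Lemma \ref{unique} gives
$$
\|\pi(a)\xi\|^2\le\langle\tilde\pi(a^*a)\xi,\xi\rangle\le c^2\|a\Omega\|^2.
$$
Consequently, there is a bounded linear map $\hat\pi:H\to B(\cH)$ with $\hat\pi(\Omega)=I$ and $\hat\pi(ax)=\pi(a)\hat\pi(x)$. Set $X_j:=\hat\pi(e_j)$. Then $\hat\pi(Z_jx)=\hat\pi(x)X_j$, and hence $\hat\pi(e_\alpha)=X_\alpha$.

If $u$ is a row contraction over $\cI$, the matrix $\left[\begin{smallmatrix}I&2u\\0&I\end{smallmatrix}\right]$ has nonnegative real part. Applying to it the relation $\varphi I_\cH\prec_c\pi$, we obtain
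\begin{equation}\label{schwarz}
\|\pi(u)\|\le r:=1-c^{-2}.
\end{equation}
Together with Lemma \ref{lift}, this shows that $\|X\|\le r<1$.

Let $C_k$ be the norm of $\hat\pi|_{H_k}$, and let $x=\sum_{i=1}^ma_ix_i$ with $a_i\in\cI$ and $x_i\in H_k$. For the row $a=(a_i)$, write $a^*a+\epsilon I=b^*b$, and set $u:=ab^{-1}$ and $y_i:=\sum_lb_{il}x_l\in H_k$. Then
$$
x=\sum u_iy_i,\qquad \sum\|y_i\|^2=\|x\|^2+\epsilon\sum\|x_i\|^2.
$$
Using \eqref{schwarz} and letting $\epsilon\to0$, we get $C_{k+1}\le rC_k$. Thus $\hat\pi$ vanishes on $\bigcap_kH_k$. On $\cF$ it agrees with evaluation at $X$, so $\pi=\pi_X$. The proof is complete.
\end{proof}

When $\cH=\CC$, the metric $\delta(X,Y)$ is the Poincar\'e--Bergman distance, by \cite[Theorem 2.4]{Po-hyp} applied to finite subfamilies. This gives the following consequence.

\begin{corollary}\label{hilbert}
Every Gleason part of the character space of $F_n^\infty$ is isometric to the open unit ball of a Hilbert space, possibly zero, with its Poincar\'e--Bergman distance. The elements of $F_n^\infty$ are holomorphic on this ball.
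\end{corollary}

\section{Analytic balls through the closure of an interpolating sequence}

From now on $n<\infty$, and all characters and parts refer to $\cM_n$. In this section we determine the part of a character which is a limit point of an interpolating sequence.

A sequence $\{\lambda_k\}\subset\BB_n$, finite or infinite, is {\it interpolating} if $F\mapsto(F(\lambda_k))$ maps $\cM_n$ onto $\ell^\infty$. It is a {\it Carleson sequence} if the Gram matrix of the normalized kernels $k_{\lambda_k}/\|k_{\lambda_k}\|$ is bounded on $\ell^2$. We use the following known results (see \cite{AM} and \cite{Ha} for the first three).
\begin{enumerate}
\item[(a)] Composition with an automorphism of $\BB_n$ is an isometry of $\cM_n$, and the multiplier $\langle\cdot,\zeta\rangle$ has norm $|\zeta|$. In particular, $\delta=\beta$ on $\BB_n$.
\item[(b)] Given operators $W_k$, there is a contractive operator-valued multiplier $F$ with $F(\lambda_k)=W_k$ if and only if $[(I-W_jW_k^*)k_{\lambda_k}(\lambda_j)]\ge0$.
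\item[(c)] Interpolating sequences are Carleson sequences.
\item[(d)] The ball $\BB_n$ is dense in the maximal ideal space of $\cM_n$ \cite{CSW}. Thus every character is the limit of an ultrafilter on $\BB_n$.
\item[(e)] If $T$ is a bounded matrix on $\ell^2$ with zero diagonal and $\epsilon>0$, then the index set has a finite partition such that the compression of $T$ to each piece has norm at most $\epsilon$ \cite{MSS}.
\end{enumerate}
Since $|1-s|\le e^{2\delta_P(s,t)}|1-t|$ on $\DD$, any two characters satisfy
\begin{equation}\label{peak}
|1-\chi(F)|\le e^{2\delta(\varphi,\chi)}|1-\varphi(F)|,\qquad\|F\|\le1,
\end{equation}
provided that $\delta(\varphi,\chi)<\infty$.

\begin{theorem}\label{balls}
Let $\{\lambda_k\}$ be a Carleson sequence, let $\cW$ be an ultrafilter on its index set, and put $L(z):=\lim_{\cW}\psi_{\lambda_k}(z)$, the limit being taken in the maximal ideal space. Then the following statements hold:
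\begin{enumerate}
\item[(i)] $L$ is an isometry of $(\BB_n,\beta)$ onto the Gleason part of $L(0)$;
\item[(ii)] each $L(z)$ lies in the closure of an interpolating sequence;
\item[(iii)] every Hoffman map at $L(0)$ is the composition of $L$ with a unitary operator on $\CC^n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\psi_k:=\psi_{\lambda_k}$. Let $0<t<1$ and define $\epsilon$ by $t^2=\frac{1-\epsilon}{1+\epsilon}$. By (e), there is $W\in\cW$ on which the Gram matrix lies between $(1-\epsilon)I$ and $(1+\epsilon)I$. The condition in (b) then holds when the targets are $t$ times the basis vectors of $\ell^2(W)$, regarded either as columns or as rows. We obtain a contractive column $(f_k)_{k\in W}$ and a contractive row $(g_k)_{k\in W}$ of multipliers such that $f_k(\lambda_k)=g_k(\lambda_k)=t$, and $f_k(\lambda_j)=g_k(\lambda_j)=0$ for the other $j\in W$.

For a family $G=(G_k)_{k\in W}$ of contractive multipliers,
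$$
\iota(G):=\sum_{k\in W}g_kG_kf_k
$$
is a contractive multiplier, and $\iota(G)(\lambda_k)=t^2G_k(\lambda_k)$. Since $\sum_l|g_lf_l|\le1$ on $\BB_n$, we have
\begin{equation}\label{local}
|\iota(G)(w)-G_k(w)|\le2\,|1-g_k(w)f_k(w)|,\qquad w\in\BB_n,\ k\in W.
\end{equation}
At $w=\psi_k(z)$, the right side is at most $2e^{2\beta(0,z)}(1-t^2)$, by \eqref{peak}.

Take $G_k=F\circ\psi_k$, where $\|F\|<1$. Then $L(z)(\iota(G))\to F(z)$ as $t\to1$, and hence $\delta(L(z),L(z'))\ge\beta(z,z')$. The reverse inequality is the Schwarz--Pick lemma. Next, fix $z$ and take the $G_k$ to be constants. If $t$ is close to $1$, the operator $G\mapsto(\iota(G)(\psi_k(z)))_k$ on $\ell^\infty(W)$ is at distance less than $1$ from the identity. Therefore $\{\psi_k(z)\}_{k\in W}$ is interpolating, which proves (ii).

Now let $\chi$ satisfy $R:=\delta(\chi,L(0))<\infty$, and let $\cV$ be any ultrafilter on $\BB_n$ converging to $\chi$. Set $\eta:=2e^{2R}(1-t^3)$ and $\eta':=\eta+\sqrt{2\eta}$, and fix $t$ so that $3e^{2R}\eta'<1$. Apply \eqref{peak} to $\sum g_kf_k$ and to $\sum g_kf_k^2$. For all $w$ in a member of $\cV$, we find that
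$$
\Big|1-\sum_kg_k(w)f_k(w)\Big|<\eta\quad\text{and}\quad|f_{k(w)}(w)|>1-\eta
$$
for some $k(w)\in W$. The terms with $k\ne k(w)$ contribute at most $\sqrt{2\eta}$ to the sum. Thus \eqref{local} implies
\begin{equation}\label{local2}
\Big|\chi(\iota(G))-\lim_{w\to\cV}G_{k(w)}(w)\Big|\le2\eta'.
\end{equation}

Let $G$ be the indicator function of a member of $\cW$. Then $L(0)(\iota(G))=t^2$, so $|1-\chi(\iota(G))|\le\eta$. The limit in \eqref{local2} is $0$ or $1$, and hence it is $1$. This means that $w\mapsto k(w)$ carries $\cV$ to $\cW$.

Let $z:=\lim_\cV\psi_{k(w)}(w)$, and suppose that $|z|=1$. For $G_k:=\langle\psi_k,z\rangle$ we have $L(0)(\iota(G))=0$ and $|1-\chi(\iota(G))|\le2\eta'$, contrary to \eqref{peak}. Therefore $z\in\BB_n$ and $\beta(w,\psi_{k(w)}(z))\to0$ along $\cV$. It follows that $\chi=L(z)$, which proves (i).

Finally, if $\chi=L(0)$, then $z=0$. The automorphisms $\psi_{k(w)}\circ\psi_w$ then converge along $\cV$ to a unitary operator $U$, and $L_\cV=L\circ U$.
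\end{proof}

\section{Energy estimates for the Drury--Arveson kernel}

In this section we prove an almost orthogonality property for differences of kernel functions. As a first application, we show that a nonconstant Hoffman map always comes from a Carleson sequence.

Put $h(z):=1-|z|^2$ and $d(z,w):=|1-\langle z,w\rangle|$. We recall that $\sqrt d$ satisfies the triangle inequality on the closed ball \cite[5.1.2]{Ru}, and that
\begin{equation}\label{geom}
\cosh\beta(z,w)=\frac{d(z,w)}{\sqrt{h(z)h(w)}},\qquad h(z)+h(w)+|z-w|^2\le2d(z,w).
\end{equation}
As in the study of Carleson measures in \cite{ARS}, we use the positivity of
\begin{equation}\label{K}
K(z,w):=\re k_w(z)=\frac{h(z)+h(w)+|z-w|^2}{2d(z,w)^2}.
\end{equation}

A {\it measure} will always be a positive measure on $\BB_n$ with finite support. Its total mass is denoted by $|\mu|$, and we set
$$
P\mu:=\sum_w\mu(w)k_w,\qquad\|\mu\|^2:=\|P\mu\|_{H_n^2}^2=\sum_{z,w}K(z,w)\mu(z)\mu(w).
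$$
Since $K>0$, we have $\sum\|\mu_i\|^2\le\|\sum\mu_i\|^2$. Separating real and imaginary parts, we also get
\begin{equation}\label{solid}
\Big\|\sum_wc(w)\mu(w)k_w\Big\|\le2\|c\|_\infty\|\mu\|
\end{equation}
for any complex function $c$.

A map $q$ from a subset of $\BB_n$ into $\BB_n$ has {\it aperture} $A\ge1$ if $d(w,q(w))\le Ah(q(w))$ for all $w$. For a measure $\mu$ on its domain, we write $q_*\mu$ for the image measure, and
$$
\|\mu\|_q:=\|\mu\|+\|q_*\mu\|.
$$
Given two such maps $q$ and $q'$, a pair $(w,w')$ is called {\it $M$-separated} if
$$
d(w,w')\ge M\min\{h(q(w)),h(q'(w'))\}.
$$

\begin{lemma}\label{dipole}
For every $A\ge1$ and $\epsilon>0$ there is $M$ such that, for all maps $q,q'$ of aperture $A$ and all measures $\mu,\nu$ on their domains,
$$
\sum\mu(w)\nu(w')\,\big|\langle k_w-k_{q(w)},\,k_{w'}-k_{q'(w')}\rangle\big|\le\epsilon\|\mu\|_q\|\nu\|_{q'},
$$
where the sum is taken over the $M$-separated pairs.
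\end{lemma}
\begin{proof}
In this proof, $C$ denotes constants which depend only on $A$. By symmetry, it is enough to consider the pairs with $d(w,w')\ge Mh(y)$, where $y:=q'(w')$. For such a pair, the triangle inequality and \eqref{geom} give
$$
(\sqrt M-\sqrt A)\sqrt{h(y)}\le\sqrt{d(w,y)}\le(1+\sqrt{2A})\sqrt{d(q(w),y)}.
$$
Thus both $x=w$ and $x=q(w)$ satisfy $d(x,y)\ge Nh(y)$, where $N\to\infty$ as $M\to\infty$. It is therefore sufficient to prove that, for $N\ge4A$ and any measure $\sigma$,
\begin{equation}\label{single}
\sum_{d(x,y)\ge Nh(y)}\sigma(x)\nu(w')\,|k_{w'}(x)-k_y(x)|\le CN^{-1/4}\|\sigma\|\,\|q'_*\nu\|,
\end{equation}
and to apply this with $\sigma=\mu$ and $\sigma=q_*\mu$.

In this sum $d(x,w')\ge d(x,y)/4$. Moreover, $|\langle y,w'-y\rangle|\le(A+1)h(y)$ and $|w'-y|^2\le2Ah(y)$. Using \eqref{K}, we deduce that
\begin{equation}\label{diff}
\begin{split}
|k_{w'}(x)-k_y(x)|&=\frac{|\langle x,w'-y\rangle|}{d(x,w')d(x,y)}\le C\,\frac{h(y)+|x-y|\sqrt{h(y)}}{d(x,y)^2}\\
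&\le CN^{-1/4}K(x,y)+CN^{1/4}\frac{h(y)}{d(x,y)^2}.
\end{split}
\end{equation}
By the Cauchy--Schwarz inequality, the first term contributes at most the right side of \eqref{single}.

To treat the second term, for $j\ge0$ let $y_j$ be the point of the segment $[0,y]$ with $h(y_j)=\min\{1,2^jh(y)\}$. Suppose that $2^jh(y)\le d(x,y)<2^{j+1}h(y)$. Then $2^{j+1}>N$, and $h(y_j)\ge2^{j-1}h(y)$ because $d\le2$. Since $d(y,y_j)\le h(y_j)$, we also have $d(x,y_j)\le6\cdot2^jh(y)$. Hence
$$
\frac{h(y)}{d(x,y)^2}\le\frac{4^{-j}}{h(y)}\le C\,2^{-j}K(x,y_j).
$$
On the other hand, any $y,\tilde y\in\BB_n$ satisfy $|y-y_j|^2\le h(y_j)$ and $d(y_j,\tilde y_j)\ge d(y,\tilde y)/2$. By \eqref{K}, it follows that $K(y_j,\tilde y_j)\le16\cdot2^jK(y,\tilde y)$. The map $y\mapsto y_j$ thus multiplies the norm of a measure by at most $4\cdot2^{j/2}$. Consequently, the second term of \eqref{diff} contributes at most
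$$
CN^{1/4}\sum_{2^{j+1}>N}2^{-j/2}\|\sigma\|\,\|q'_*\nu\|\le CN^{-1/4}\|\sigma\|\,\|q'_*\nu\|.
$$
This proves \eqref{single}.
\end{proof}

When a multiplier takes different values at $w$ and at $q(w)$, the energies of separated pieces add, up to a constant.

\begin{lemma}\label{additive}
Let $F\in\cM_n$, let $a\ne b$ be complex numbers, and let $A\ge1$. There are $M$ and $C$ with the following property. Suppose that $q:U\to\BB_n$ has aperture $A$, and that
\begin{equation}\label{values}
|F(w)-a|\le\frac{|a-b|}8,\qquad|F(q(w))-b|\le\frac{|a-b|}8,\qquad w\in U.
\end{equation}
Suppose also that $U$ is partitioned into sets $U_i$, and that points in different sets are $M$-separated with respect to $q=q'$. Then every measure $\mu$ on $U$ satisfies
$$
\|\mu\|_q^2\le C\sum_i\|\mu_i\|_q^2,\qquad\text{where }\mu_i:=\mu|_{U_i}.
$$
\end{lemma}
\begin{proof}
Put $D:=P\mu-P(q_*\mu)$, and let $T$ be the adjoint of multiplication by $F-a$. Since $Tk_w=\overline{(F(w)-a)}k_w$, relations \eqref{solid} and \eqref{values} give
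$$
\big\|TD+\overline{(b-a)}P(q_*\mu)\big\|\le\frac{|a-b|}4\|\mu\|_q.
$$
Because $\|\mu\|_q\le\|D\|+2\|q_*\mu\|$, we obtain $\|\mu\|_q\le C_1\|D\|$ with $C_1:=2+4\|T\|/|a-b|$. Choose $M$ by Lemma \ref{dipole} for $\epsilon=1/(2C_1^2)$. Expanding $\|D\|^2$ according to the partition, we find that
$$
\|\mu\|_q^2\le C_1^2\|D\|^2\le C_1^2\sum_i\|\mu_i\|_q^2+\frac12\|\mu\|_q^2,
$$
which completes the proof.
\end{proof}

\begin{proposition}\label{nonconstant}
If a Hoffman map $L_\cU$ is not constant, then $L_\cU(0)$ belongs to the range of one of the maps $L$ of Theorem \ref{balls}.
\end{proposition}
\begin{proof}
Choose $z\in\BB_n$ and $F\in\cM_n$ such that $a:=L_\cU(0)(F)$ and $b:=L_\cU(z)(F)$ are different, and put $q(w):=\psi_w(z)$. Since $\beta(w,q(w))=\beta(0,z)$, relation \eqref{geom} shows that $q$ has finite aperture and that $h(q(w))$ is comparable to $h(w)$. Choose $U\in\cU$ on which \eqref{values} holds. Let $\Lambda$ be a maximal subset of $U$ whose points are at mutual $\beta$-distance at least $R$.

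If $R$ is large, distinct points of $\Lambda$ are $M$-separated, by \eqref{geom}. Lemma \ref{additive}, for the partition into singletons, gives $\|\mu\|^2\le C\sum\mu(w)^2\|k_w\|^2$ for all measures on $\Lambda$. In view of \eqref{solid}, $\Lambda$ is a Carleson sequence.

Each $w\in U$ has the form $\psi_{\lambda(w)}(z(w))$, with $\lambda(w)\in\Lambda$ and $\beta(0,z(w))<R$. Let $\cW$ be the image of $\cU$ under $\lambda$, and let $z_0:=\lim_\cU z(w)$. Then $\beta(w,\psi_{\lambda(w)}(z_0))\to0$ along $\cU$, and hence $L_\cU(0)=L(z_0)$.
\end{proof}

\section{Almost orthogonal cones of kernel functions}

In this section we consider ultrafilters whose Hoffman maps are constant. We show that, if two of them have different limits, then they contain sets whose kernels generate almost orthogonal cones.

We use a version of the Bergman tree of \cite{ARS}. For $j\ge1$, let $N_j$ be a maximal $2^{-j}$-separated subset of the unit sphere for the metric $\sqrt d$. The {\it vertices} of level $j$ are the points $(1-4^{-j})^{1/2}\zeta$, $\zeta\in N_j$. The only vertex of level $0$ is the origin. Thus $h=4^{-j}$ on level $j$. The parent of a vertex of level $1$ is the origin. To a vertex of level $j+1\ge2$ we assign a parent of level $j$ whose direction is within $2^{-j}$ of its own. We denote the resulting tree by $\cT$.

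If $4^{-j-1}<h(w)\le4^{-j}$, choose a vertex $v(w)$ of level $j$, whose direction is within $2^{-j}$ of $w/|w|$ when $j\ge1$. The {\it chain} of $w$ is the sequence of vertices leading from $v(w)$ to the origin. The tree has the following properties.
\begin{enumerate}
\item[(T1)] If $x$ is in the chain of $w$, then $d(w,x)\le16h(x)$.
\item[(T2)] The number of vertices in a $\beta$-ball is bounded in terms of its radius.
\item[(T3)] For each $M\ge1$ there is $R(M)$ with the following property. Let $s=4^{-j}$, $j\ge0$, and $d(w,w')\le Ms$. If $x,x'$ are the first vertices with $h\ge s$ in the chains of $w,w'$, then $\beta(x,x')\le R(M)$.
\end{enumerate}
Indeed, (T1) follows from the triangle inequality by summing a geometric series. Property (T2) follows from \eqref{geom}, since a $\sqrt d$-ball of radius $r\le1$ on the sphere has area comparable to $r^{2n}$ \cite[5.1.4]{Ru}. In (T3), we have $h(w),h(w')\le2Ms$, so $h(x)$ and $h(x')$ lie in $[s,8Ms]$. Then $d(x,x')\le CMs$ by (T1), and \eqref{geom} applies.

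If a vertex $x$ belongs to the chain of every point in the support of $\mu$, then (T1) and \eqref{K} give $\re\langle P\mu,k_x\rangle\ge|\mu|/(512h(x))$. Therefore
\begin{equation}\label{mass}
|\mu|^2/h(x)\le C_0\|\mu\|^2,\qquad C_0:=512^2.
\end{equation}

Let $Y\subset\BB_n$ and $R>\beta(0,Y)$. Call a vertex $x$ {\it marked} if $\beta(x,y)\le R$ for some $y\in Y$. In particular, the origin is marked. The {\it stopping map} $Q$ associated with $(Y,R)$ sends $w$ to the first marked vertex in its chain. It has aperture $16$.

\begin{proposition}\label{thin}
Let $\cU$ be an ultrafilter on $\BB_n$ such that $L_\cU$ is constant. Let $F\in\cM_n$ and $a:=\lim_\cU F$, and suppose that $\inf_Y|F-a|>0$. Let $Q$ be the stopping map associated with $(Y,R)$. Then, for every $\epsilon>0$, there is $U\in\cU$ such that $Q(w)\ne v(w)$ for $w\in U$, and
$$
\|Q_*\mu\|\le\epsilon\|\mu\|\quad\text{for every measure $\mu$ on $U$.}
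$$
\end{proposition}
\begin{proof}
We shrink $U$ several times, using the fact that $\cU$ contains one piece of any finite partition. Throughout, $U_x:=\{w\in U:Q(w)=x\}$ and $\mu_x:=\mu|_{U_x}$.

{\it Step 1: separation.} For each marked vertex $x$, choose $y(x)\in Y$ with $\beta(x,y(x))\le R$, and put $q(w):=y(Q(w))$. By \eqref{geom}, $q$ has finite aperture and $h(q(w))$ is comparable to $h(Q(w))$. The number $b:=\lim_\cU F\circ q$ is different from $a$. Choose $U\in\cU$ on which \eqref{values} holds.

Let $M\ge1$. For $x\in\cT$, let $\hat x$ be the first marked vertex among $x$ and its ancestors. Draw an arrow from each marked vertex $x'$ to every vertex $\hat x\ne x'$ for which $\beta(x,x')\le R(M)$. By (T2), the number of arrows leaving a vertex is bounded, say by $N$. Every finite subgraph then has a vertex of degree at most $2N$, so the whole graph can be properly colored with $2N+1$ colors. We may assume that all the vertices $Q(w)$, $w\in U$, have the same color.

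We claim that
\begin{equation}\label{sep}
d(w,w')\ge M\min\{h(Q(w)),h(Q(w'))\}\quad\text{if }w,w'\in U,\ Q(w)\ne Q(w').
\end{equation}
Suppose instead that $s:=h(Q(w'))\le h(Q(w))$ and $d(w,w')<Ms$. The vertices in (T3) then satisfy $x'=Q(w')$ and $\hat x=Q(w)$. Thus an arrow joins two vertices of the same color, which is impossible.

If $M$ is large enough, \eqref{sep} allows us to apply Lemma \ref{additive} to $q$ and the partition $\{U_x\}$. By \eqref{mass}, $\|\mu_x\|_q\le C\|\mu_x\|$. Harnack's inequality for $K$, in each variable, gives $\|Q_*\mu\|\le e^{2R}\|q_*\mu\|$. Hence there is $C_2$ such that
\begin{equation}\label{quasi}
\|Q_*\mu\|^2\le C_2\sum_x\|\mu_x\|^2\quad\text{for every measure $\mu$ on $U$.}
\end{equation}

{\it Step 2: paving.} For $x\in Q(U)$, let $\gamma_x$ be the capacity of $U_x$, that is, the supremum of $|\sigma|^2/\|\sigma\|^2$ over the nonzero measures $\sigma$ on $U_x$. It is finite by \eqref{mass}. Given finitely many numbers $t_x\ge0$, choose measures $\mu_x$ on $U_x$ with $|\mu_x|=t_x\sqrt{\gamma_x}$ and $\|\mu_x\|^2\le2t_x^2$. Then \eqref{quasi} yields
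$$
\sum_{x,x'}t_xt_{x'}\sqrt{\gamma_x\gamma_{x'}}\,K(x,x')\le2C_2\sum_xt_x^2.
$$
The symmetric matrix $[\sqrt{\gamma_x\gamma_{x'}}K(x,x')]$ has positive entries, so it is bounded on $\ell^2$. Apply the paving theorem (e) to its off-diagonal part, with the bound $\epsilon^2/2$. Keeping the numbers $\gamma_x$ fixed, shrink $U$ so that $Q(U)$ lies in one piece. For every measure $\mu$ on $U$, we now have
\begin{equation}\label{paved}
\|Q_*\mu\|^2\le\frac{\epsilon^2}2\sum_x\frac{|\mu_x|^2}{\gamma_x}+\sum_x\frac{|\mu_x|^2}{h(x)}\le\frac{\epsilon^2}2\|\mu\|^2+\sum_x\frac{|\mu_x|^2}{h(x)}.
\end{equation}

{\it Step 3: the diagonal.} Since $L_\cU$ is constant, $F\circ\psi_w\to a$ along $\cU$, uniformly on compact sets. As $q(w)\in Y$, we must have $\beta(w,q(w))\to\infty$. By (T1) and \eqref{geom}, this forces $h(Q(w))/h(w)\to\infty$.

Choose $m\ge1$ with $C_04^{-m}\le\epsilon^2/2$. We may assume that the chain of each $w\in U$ contains a vertex exactly $m$ steps before $Q(w)$. By (T1) and (T2), once $Q(w)$ is given, the number of possibilities for this vertex is bounded. Enumerate these possibilities, and shrink $U$ so that the index is the same for all $w\in U$. The chains of all the points of $U_x$ then pass through one vertex at which $h=4^{-m}h(x)$. Hence \eqref{mass} gives
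$$
\sum_x\frac{|\mu_x|^2}{h(x)}\le C_04^{-m}\sum_x\|\mu_x\|^2\le\frac{\epsilon^2}2\|\mu\|^2.
$$
Together with \eqref{paved}, this completes the proof.
\end{proof}

We come to the result announced at the beginning of the section.

\begin{theorem}\label{cones}
Let $\cU,\cV$ be ultrafilters on $\BB_n$ which converge to different characters, and assume that $L_\cU$ and $L_\cV$ are constant. Then, for every $\epsilon>0$, there are $U\in\cU$ and $V\in\cV$ such that
\begin{equation}\label{orth}
|\langle P\mu,P\nu\rangle|\le\epsilon\|\mu\|\,\|\nu\|
\end{equation}
for all measures $\mu$ on $U$ and $\nu$ on $V$.
\end{theorem}
\begin{proof}
Choose $F\in\cM_n$ with $\lim_\cU F=0$ and $\lim_\cV F=1$, and put
$$
Y:=\{|F|\ge1/2\},\qquad Y':=\{|F|\le1/2\}.
$$
Let $0<\eta<1$, and let $M\ge1$ be given by Lemma \ref{dipole} for the aperture $16$ and the bound $\eta$. Take $R\ge R(4M)$ larger than $\beta(0,Y)$ and $\beta(0,Y')$. Let $Q,Q'$ be the stopping maps associated with $(Y,R)$ and $(Y',R)$. Choose $U\in\cU$ and $V\in\cV$ by Proposition \ref{thin}, with the bound $\eta$.

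Every pair $(w,w')\in U\times V$ is $M$-separated with respect to $Q,Q'$. To see this, put $s:=\frac14\min\{h(Q(w)),h(Q'(w'))\}$, and suppose that $d(w,w')<4Ms$. The vertices $x,x'$ in (T3) satisfy $\beta(x,x')\le R$, and they come strictly before $Q(w)$ and $Q'(w')$ in their chains. Thus $x$ is not marked for $Y$, so $x'\notin Y$. Likewise $x'$ is not marked for $Y'$, so $x'\notin Y'$. This contradicts $Y\cup Y'=\BB_n$.

Lemma \ref{dipole} now gives
$$
|\langle P\mu-P(Q_*\mu),\,P\nu-P(Q'_*\nu)\rangle|\le4\eta\|\mu\|\,\|\nu\|.
$$
Since $\|Q_*\mu\|\le\eta\|\mu\|$ and $\|Q'_*\nu\|\le\eta\|\nu\|$, we obtain \eqref{orth} with $\epsilon=7\eta$.
\end{proof}

\section{The Gleason parts of the maximal ideal space of $\cM_n$}

In this section we pass from the Hilbert space inequality \eqref{orth} to contractive multipliers, and we complete the classification of the parts.

\begin{proposition}\label{separate}
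Let $0<r<1$ and $\tau(s):=\frac{r-s}{1-rs}$. Suppose that $U,V\subset\BB_n$ satisfy \eqref{orth} with $\epsilon<\frac{1-r}{8(1+r)}$. Then there is $G\in\cM_n$ such that
$$
\|G\|\le1,\qquad|G|\le\frac12\ \text{ on }U,\qquad|\tau\circ G|\le\frac12\ \text{ on }V.
$$
\end{proposition}
\begin{proof}
The unit ball of $\cM_n$ is compact for pointwise convergence, so we may assume that $U$ and $V$ are finite. We begin with two observations.

First, multiplication by $k_w$ is the inverse of $I$ minus a strict contraction, so it has positive real part. Hence $e^{-P\mu}$ is a contractive multiplier for every measure $\mu$.

Second, let $u\ge0$ be a function on a finite set. Since $K\ge1/2$, the functional $\|\mu\|^2-2\int u\,d\mu$ attains its minimum over the measures on that set. The first order conditions for a minimizer are
\begin{equation}\label{obstacle}
\re P\mu\ge u\ \text{ on the set},\qquad\|\mu\|^2=\int u\,d\mu.
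\end{equation}

Put $U_j:=U$ for even $j$, and $U_j:=V$ for odd $j$. Starting from the constant $G_0:=r$, define
$$
G_{j+1}:=\tau\circ\big(G_je^{-P\mu_j}\big),
$$
where $\mu_j$ satisfies \eqref{obstacle} on $U_j$ for the function $u_j:=\max\{2|G_j|-1,0\}$. By von Neumann's inequality, each $G_j$ is a contractive multiplier. Since $\ln t\le t-1$, we have $|G_je^{-P\mu_j}|\le1/2$ on $U_j$. As $\tau$ is an involution and $\tau\circ G_0=0$, it follows that
\begin{equation}\label{half}
|\tau\circ G_j|\le\frac12\quad\text{on }U_{j+1},\qquad j\ge0.
\end{equation}

The Lipschitz constant of $\tau$ on the closed disc is $\ell:=\frac{1+r}{1-r}$. Thus $|G_{j+1}-\tau\circ G_j|\le\ell|P\mu_j|$, and \eqref{half} gives $u_{j+1}\le2\ell|P\mu_j|$ on $U_{j+1}$. Apply \eqref{orth} to $\mu_j$ and to the restrictions of $\mu_{j+1}$ to the four sets where the real part, or the imaginary part, of $P\mu_j$ has a fixed sign. Using \eqref{obstacle}, we obtain
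$$
\|\mu_{j+1}\|^2\le2\ell\int|P\mu_j|\,d\mu_{j+1}\le8\ell\epsilon\,\|\mu_j\|\,\|\mu_{j+1}\|.
$$
Since $8\ell\epsilon<1$, we conclude that $P\mu_j\to0$ in $H_n^2$. By \eqref{obstacle}, $u_{2j}\to0$ on $U$. In view of \eqref{half}, any pointwise cluster point of $\{G_{2j}\}$ has the required properties.
\end{proof}

We are ready to prove the main result of the paper.

\begin{theorem}\label{hoffman}
Let $n<\infty$, and let $\varphi$ be a character of $\cM_n$. Then the following statements are equivalent:
\begin{enumerate}
\item[(i)] the Gleason part of $\varphi$ has more than one point;
\item[(ii)] $\varphi$ lies in the closure of an interpolating sequence;
\item[(iii)] every Hoffman map at $\varphi$ is an isometry of $(\BB_n,\beta)$ onto the Gleason part of $\varphi$, equipped with $\delta$;
\item[(iv)] some Hoffman map at $\varphi$ is not constant.
\end{enumerate}
\end{theorem}
\begin{proof}
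The implication (ii)$\implies$(iii) follows from (c) and Theorem \ref{balls}. Hoffman maps at $\varphi$ exist by (d), so (iii) implies (iv). By the Schwarz--Pick lemma, the range of a Hoffman map lies in one part, so (iv) implies (i).

Assume (i), and let $\chi\ne\varphi$ satisfy $\delta(\varphi,\chi)<\infty$. By (d), there are ultrafilters $\cU,\cV$ on $\BB_n$ converging to $\varphi,\chi$. Suppose that $L_\cU$ and $L_\cV$ are both constant. For each $r\in(0,1)$, Theorem \ref{cones} and Proposition \ref{separate} provide a contractive multiplier $G$ with $|\varphi(G)|\le1/2$ and $|\tau(\chi(G))|\le1/2$. Hence
$$
\delta(\varphi,\chi)\ge\delta_P(\varphi(G),\chi(G))\ge\tanh^{-1}r-2\tanh^{-1}\frac12.
$$
Letting $r\to1$, we reach a contradiction.

Therefore one of the two Hoffman maps is not constant. By Proposition \ref{nonconstant}, one of $\varphi,\chi$ belongs to the range of a map $L$ as in Theorem \ref{balls}. This range is a whole part, so it contains $\varphi$. Now Theorem \ref{balls}(ii) gives (ii), and the proof is complete.
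\end{proof}

We remark that one-point parts do occur. The sets which lie within bounded $\beta$-distance of a Carleson sequence are closed under finite unions. The ball itself is not such a set: Carleson sequences satisfy $\sum h(\lambda_k)<\infty$, and by (T2) this would force $\sum_{x\in\cT}h(x)<\infty$, whereas level $j$ has about $4^{jn}$ vertices. Hence some ultrafilter contains none of these sets. Its Hoffman map is constant, by the proof of Proposition \ref{nonconstant}.

The distance $\delta$ between two characters of a quotient algebra does not change when they are regarded as characters of the original algebra. Since $\cM_n$ is a quotient of $F_n^\infty$ (see \cite{AP}, \cite{DP2}), we can transfer the theorem in both directions.

\begin{corollary}
Let $n<\infty$.
\begin{enumerate}
\item[(i)] If one of the Hilbert balls of Corollary \ref{hilbert} meets the closure of $\BB_n$ in the character space of $F_n^\infty$, then the intersection is a point or an isometric copy of $\BB_n$.
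\item[(ii)] Let $V\subset\BB_n$ be nonempty, and equip $\cM_n|_V$ with the quotient norm. Then every Gleason part of $\cM_n|_V$ is a point or is isometric to the common zero set in $(\BB_n,\beta)$ of a family of multipliers.
\end{enumerate}
\end{corollary}
\begin{proof}
The intersection in (i) is a part of $\cM_n$. In (ii), a part with more than one point consists of those characters $L_\cU(z)$, in one nontrivial part of $\cM_n$, which annihilate every $F$ with $F|_V=0$. Each function $z\mapsto L_\cU(z)(F)$ is a multiplier, being a pointwise limit of multipliers of norm $\|F\|$.
\end{proof}

\end{document}
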